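\documentclass[11pt, oneside]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\DeclareMathOperator{\Ho}{Ho}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\map}{map}
\newcommand{\zp}{\mathbb{Z}_{(p)}}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\HZ}{H\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\R}{\mathcal{R}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{maintheorem}{Theorem}

\title{Franke's Model is the Only Exotic Monoidal Model}
\author{Claude}
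\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We show that for $2p-2>n^2+n$, every monoidal model for the $E(n)$-local stable homotopy category is equivalent either to $E(n)$-local spectra or to Franke's algebraic model. In particular, every exotic monoidal model is algebraic.
\end{abstract}

\section*{Introduction}

A stable homotopy theory need not be determined by its triangulated homotopy category. Spectra are determined in this way, by a theorem of Schwede \cite{Sch07}, and so are $K$-local spectra at $p=2$, by a theorem of Roitzheim \cite{Roi07}. At large primes the $E(n)$-local stable homotopy category $\Ho(L_n\Sp)$ behaves differently. For $2p-2>n^2+n$ it is equivalent to the derived category of quasi-periodic chain complexes of $E(n)_*E(n)$-comodules. This \emph{exotic model} is due to Franke \cite{Fra96}, and the equivalence was established in the full range by Patchkoria and Pstr\k{a}gowski \cite{PP21}.

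Barnes and Roitzheim \cite{BR11} asked how many exotic models there are, and proposed monoidal structures as a tool for finding out. They proved that Franke's model is a monoidal model category. Roitzheim later asked whether all exotic models are algebraic \cite{Roi13}.

Since then, the two known monoidal structures have been compared with increasing precision. Ganter's isomorphism \cite{Gan07} was followed by the asymptotic equivalence of Barthel, Schlank and Stapleton \cite{BSS20}. Barkan \cite{Bar23} then showed that the two homotopy categories are equivalent as tensor triangulated categories if $2p-2>n^2+3n$. These results leave open whether there is a third monoidal model. Balchin, Roitzheim and Williamson \cite{BRW23} study when there is only one. The closest result to ours is in \cite{Roi13}: modules over the $K(1)$-local sphere have at most one algebraic model that is compatible with the smash product. There, the height is one and algebraicity is a hypothesis.

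We answer both questions for monoidal models, at all heights and in the whole of Franke's range. Let $\alpha_1$ be a generator of the $p$-local stable stem in degree $2p-3$.

\begin{maintheorem}
Let $n\geq 1$ and $2p-2>n^2+n$. Let $\C$ be a presentable stable $\infty$-category with a monoidal product that preserves colimits in each variable. Assume that there is a triangulated equivalence
\[
\Phi\colon \Ho(L_n\Sp)\longrightarrow \Ho(\C)
\]
sending the sphere to the unit. Then exactly one of the following holds.
\begin{itemize}
\item The class $\alpha_1$ acts non-trivially on the unit, and $\C$ is monoidally equivalent to $L_n\Sp$.
\item The class $\alpha_1$ acts trivially on the unit, and $\C$ is equivalent to Franke's model.
\end{itemize}
\end{maintheorem}

The product on $\C$ need not be symmetric or braided, and $\Phi$ need not respect it. In the second case we obtain a unit-preserving equivalence of stable $\infty$-categories. We do not claim that this equivalence is monoidal.

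The main point is that a monoidal structure forces an exotic model to be algebraic. The endomorphisms of the unit form an $\EE_2$-ring spectrum $R$. If $\alpha_1$ vanishes in $R$, we construct a map of associative ring spectra $\HZ\to R$. There are infinitely many non-zero obstruction groups for this. We show that the obstructions can be made to vanish, using the Hopkins--Mahowald theorem and the homotopy theory of $\Omega(S^3\langle 3\rangle)$.

Next, we lift the endomorphism dga of Franke's model to the sphere spectrum and show that the lift maps to $R$. The $\EE_2$-structure lets us multiply these two maps, and their product is the equivalence we want. If instead $\alpha_1$ is non-zero in $R$, then $\C$ is standard at height one, and we show that this determines the higher heights. For $n=1$ this last criterion is due to Roitzheim \cite[Section 6]{Roi07}.

\subsubsection*{Organisation}

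In Section \ref{models} we say what we mean by a model and recall the Adams spectral sequence. Section \ref{heightone} compares comodules at height $n$ with comodules at height one, which gives us the homotopy groups of $R$ that we need.

Section \ref{unit} contains the construction of the map $\HZ\to R$. It concerns general $\EE_2$-ring spectra and can be read on its own.

In Section \ref{cobar} we bound the Hochschild cohomology of the cobar algebra and lift this algebra to the sphere. We use the lift in Section \ref{Franke} to recognise Franke's model. Section \ref{standard} deals with the case $\alpha_1\neq 0$.

Finally, in Section \ref{monoidal}, we deduce the theorem and relate it to Barkan's results on the tensor triangulated structure.

\section{Models}\label{models}

In this section we isolate the properties of a model that we are going to use. Throughout, $n\geq 1$ and
\[
q=2p-2,\qquad d=n^2+n,\qquad q>d.
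\]
It follows that $p$ is odd and $p>n+1$. We fix a primitive root $r>1$ modulo $p^2$.

All spectra are $p$-local, including the sphere $\sph$ and the Eilenberg--Mac Lane spectrum $\HZ$. A \textbf{ring spectrum} is an $\EE_1$-algebra, and $F(-,-)$ denotes a mapping spectrum. We write $E=E(n)$ and $\Gamma=E_*E$, so that $E_*=\zp[v_1,\dots,v_{n-1},v_n^{\pm1}]$. Let $\A$ be the category of graded $\Gamma$-comodules, with the shift chosen such that $E_*(S^j)=E_*[j]$. A comodule is \textbf{pure} if it is concentrated in degrees divisible by $q$.

Since $p>n+1$, we have the following, see \cite[Section 2]{Pst21}.

\begin{theorem}[Franke, Pstr\k{a}gowski]\label{dimension}
Every object of $\A$ has injective dimension at most $d$.
\end{theorem}

\begin{definition}\label{model}
A \textbf{model} is a presentable stable $\infty$-category $\C$ with a compact generator $S$ and a functor $H\colon\Ho(\C)\to\A$ such that
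\begin{itemize}
\item $H$ is homological, preserves coproducts, sends the suspension to the shift and detects zero objects,
\item every injective comodule has the form $HJ$ for an object $J$ such that $H\colon[X,J]\to\Hom(HX,HJ)$ is bijective for all $X$,
\item $HS\cong E_*$.
\end{itemize}
A \textbf{monoidal model} is a model with a monoidal structure whose product preserves colimits in each variable and whose unit is $S$.
\end{definition}

The functor $H$ is an adapted homology theory in the sense of \cite{PP21}. We ask for no compatibility between $H$ and the monoidal product.

For $Y\in\C$, choose an injective resolution $HY\to I^0\to\dots\to I^d$. The first two axioms realise it by an \textbf{Adams resolution}
\begin{equation}\label{resolution}
Y^s\longrightarrow J^s\longrightarrow Y^{s+1},\qquad Y^0=Y,\quad Y^{d+1}=0,\quad HJ^s=I^s.
\end{equation}
These are cofibre sequences that $H$ sends to short exact sequences. They give the Adams spectral sequence
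\[
\Ext^s_\A(HX[j],HY)\Longrightarrow[X,Y]_{j-s}.
\]

\begin{lemma}\label{collapse}
In a model, any composite of $d+1$ maps that are killed by $H$ is zero. If $HX$ and $HY$ are pure, then
\[
[X,Y]_{j-s}\cong\Ext^s_\A(HX[j],HY)\qquad\mbox{for } q\mid j \mbox{ and } 0\leq s<q.
\]
For $s=0$ this isomorphism is induced by $H$.
\end{lemma}

\begin{proof}
A map to $Y^s$ that is killed by $H$ lifts to $\Sigma^{-1}Y^{s+1}$, which gives the first statement. In the pure case, the $E_2$-term vanishes unless $q\mid j$ and $s\leq d<q$. So there are no differentials and no extensions.
\end{proof}

The category $L_n\Sp$ is a monoidal model, with $S=L_n\sph$ and $H=E_*$. The conditions on $S$ and $H$ only involve the triangulated homotopy category. Hence the category $\C$ in the theorem of the introduction is a monoidal model, with $H=E_*\Phi^{-1}$.

\textbf{Franke's model} is the $\infty$-category of quasi-periodic chain complexes in $\A$, localised at the quasi-isomorphisms. By \cite{BR11} it is monoidal, and its unit is the periodification $\mathbb{P}E_*$. Homology in degree zero satisfies the three axioms, see \cite[Section 7.1]{PP21}. The unit is compact by the Adams spectral sequence.

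To see that the unit generates, recall that the quasi-projective model structure of \cite{BR11} builds every object from periodified dualisable comodules. Each dualisable comodule has a finite filtration by shifts of the comodules $E_*/(p,v_1,\dots,v_{i-1})$, $0\le i\le n$, see \cite{HS05}. So Franke's model is a monoidal model.

For any model we write
\[
R=F(S,S).
\]
By Morita theory \cite{SS03}, $\C$ is equivalent to the category of $R$-modules. If the model is monoidal, then $R$ is an $\EE_2$-ring spectrum \cite[Section 7.1.2]{HA}. Our task is to determine the underlying ring spectrum of $R$.

\section{Restriction to height one}\label{heightone}

We are going to show that maps between certain free comodules can be detected at height one. Let $K=E(1)$ and let $\A_1$ be the category of $K_*K$-comodules.

Hovey and Strickland \cite{HS05} proved that $E(m)_*\otimes_{BP_*}-$ identifies the category of $E(m)_*E(m)$-comodules with the quotient of the category of $BP_*BP$-comodules by the $v_m$-torsion comodules. A $v_m$-torsion comodule is $v_i$-torsion for all $0\leq i\leq m$, where $v_0=p$, by \cite{JY80}. Hence there is an exact, colimit-preserving quotient functor
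\[
\rho\colon\A\longrightarrow\A_1\qquad\mbox{with}\qquad\rho(E_*X)=K_*X.
\]
The comodules in its kernel are $(p,v_1)$-power torsion.

Bousfield \cite{Bou85} described the pure objects of $\A_1$, see also \cite[Section 4]{BR11}. Taking the degree zero part embeds them fully faithfully into $\zp$-modules with Adams operations $\psi^k$, $k\in\zp^\times$. Rationally, such a module is a sum of eigenspaces on which $\psi^k=k^{t(p-1)}$, for $t\in\mathbb{Z}$. For $M\in\A$ we put
\[
\lambda M=(\rho M)_0,
\]
which we regard as a $\zp[\psi]$-module via $\psi=\psi^r$. The functor $\lambda$ is exact and preserves colimits. It sends $E_*[-tq]$ to $\zp$ with $\psi=r^{t(p-1)}$.

\begin{definition}
A \textbf{lattice} is a comodule that has a finite filtration whose quotients are of the form $E_*[tq]$, $t\in\mathbb{Z}$.
\end{definition}

If $V$ is a lattice, then $\lambda V$ is free of finite rank over $\zp$.

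\begin{lemma}\label{lattices}
The functor $\lambda$ is fully faithful on lattices.
\end{lemma}

\begin{proof}
Let $V$ and $W$ be lattices and let $T$ be in the kernel of $\rho$. We claim that $\Hom_\A(T,W)=\Ext^1_\A(T,W)=0$. For $n=1$ we have $T=0$. For $n\geq2$ the sequence $p,v_1$ is regular on $W$, so the corresponding groups of $E_*$-module maps and extensions vanish. Thus, in an extension of comodules $W\to M\to T$, the $(p,v_1)$-power torsion submodule of $M$ maps isomorphically to $T$. It is a subcomodule because the ideal $(p,v_1)$ is invariant. This proves the claim.

As $\rho$ is a quotient functor, the claim implies that $\Hom(V,W)=\Hom(\rho V,\rho W)$. Finally, a map $\lambda V\to\lambda W$ that commutes with $\psi^r$ preserves the rational eigenspaces. Since $\lambda W$ is torsion-free, it commutes with all $\psi^k$.
\end{proof}

\begin{corollary}\label{groups}
In any model, $\pi_{tq}R=0$ and $p\cdot\pi_{tq-1}R=0$ for all $t$ prime to $p$.
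\end{corollary}

\begin{proof}
By Lemma \ref{collapse}, these groups are $\Hom_\A(E_*,E_*[-tq])$ and $\Ext^1_\A(E_*,E_*[-tq])$. By Lemma \ref{lattices} they embed into the corresponding groups over $\zp[\psi]$. Those are $0$ and $\zp/(r^{t(p-1)}-1)=\mathbb{Z}/p$.
\end{proof}

Lattices arise from spectra as follows. A \textbf{pure finite spectrum} is a finite spectrum whose cells have dimensions divisible by $q$. Its $E$-homology is a lattice. We call a spectrum $Z$ \textbf{ind-pure} if every map from a finite spectrum to $Z$ factors through a pure finite spectrum.

For such a $Z$, the pure finite spectra over $Z$ are cofinal in the filtered category of all finite spectra over $Z$, both formed in the homotopy category. So for every homology theory $h$, the value $h(Z)$ is the filtered colimit of the $h(X)$ over all maps $X\to Z$ with $X$ pure finite. The next lemma is a variant of the even generation of Landweber exact theories in \cite[Section 2]{HS99}.

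\begin{lemma}\label{indpure}
The spectrum $K$, the smash powers of $E$ and their retracts are ind-pure. In particular, $\Gamma=E_*E$ is a filtered colimit of lattices.
\end{lemma}

\begin{proof}
A map from a finite spectrum $X$ to $E$ is an element $\sum e_i\otimes b_i$ of $E_*\otimes_{BP_*}BP_*(DX)$. So it factors through $\bigvee\Sigma^{|e_i|}BP$, and hence through a finite skeleton of this spectrum, which is pure. The same argument applies to $K$. Ind-pure spectra are closed under smash products and retracts.
\end{proof}

\section{Maps out of the Eilenberg--Mac Lane spectrum}\label{unit}

The Hopkins--Mahowald theorem gives a map from $H\Fp$ to any $\EE_2$-ring spectrum in which $p=0$. In this section we prove an integral statement in which $\alpha_1$ plays the role of $p$. Here $p$ can be any odd prime.

\begin{theorem}\label{EM}
Let $R$ be a $p$-local $\EE_2$-ring spectrum in which $\alpha_1=0$. Assume that
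\[
\pi_{tq}R=0\quad\mbox{and}\quad p\cdot\pi_{tq-1}R=0\qquad\mbox{for all } t>0 \mbox{ with } t\equiv1\bmod p.
\]
Then there is a map of ring spectra $\HZ\to R$.
\end{theorem}

We first turn this into a lifting problem. The unit $1-p\in\pi_0\sph$ gives a map $S^3\to B^3GL_1\sph$. Passing to $3$-connected covers and localising at $p$, we obtain
\[
\xi\colon Y\longrightarrow B,\qquad\mbox{where}\quad Y=S^3\langle3\rangle_{(p)}\quad\mbox{and}\quad B=B^3SL_1\sph.
\]

\begin{theorem}[Hopkins--Mahowald]\label{HM}
The Thom ring spectrum of $\Omega^2\xi$ is $\HZ$.
\end{theorem}

The $p$-complete statement is in \cite[Section 5.2]{ACB19}. It implies the $p$-local one, because the Thom spectrum has finite type and its $\pi_0$ is $\zp$.

Let $\mathcal{O}$ be the space of pairs $(L,u)$, where $L$ is a spectrum equivalent to $\sph$ and $u\colon L\to R$ represents a unit of $\pi_0R$. This is a grouplike $\EE_2$-space, and forgetting $u$ is an $\EE_2$-map $\mathcal{O}\to BGL_1\sph$ with fibre $GL_1R$. We deloop twice and pull back to $B$, which gives a fibre sequence
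\begin{equation}\label{fibration}
B^2GL_1R\longrightarrow\widetilde{B}\longrightarrow B.
\end{equation}
For $i\geq 4$, its boundary map on $\pi_iB$ is the unit map $\pi_{i-3}\sph\to\pi_{i-3}R$, up to sign. Let $\zeta$ be the composite
\[
\zeta\colon\Sigma\Omega Y\longrightarrow Y\xrightarrow{\ \xi\ }B,
\]
where the first map is the evaluation.

\begin{lemma}\label{lifting}
If $\zeta$ lifts to $\widetilde{B}$, then there is a map of ring spectra $\HZ\to R$.
\end{lemma}

\begin{proof}
The fibre is connected, so we may take the lift to be pointed. Its adjoint is a lift $\Omega Y\to\Omega\widetilde{B}$ of $\Omega\xi$. Looping once more gives an $\EE_1$-map $\Omega^2Y\to\mathcal{O}$ that lifts $\Omega^2\xi$. By \cite[Theorem 3.5]{ACB19}, such a lift determines an $\EE_1$-map from the Thom spectrum to $R$. Now apply Theorem \ref{HM}.
\end{proof}

Let us recall the homology of $\Omega Y$. The $p$-local Serre spectral sequence of $S^1\to\Omega Y\to\Omega S^3$ is multiplicative. It starts with $\zp[x]\otimes\Lambda(e)$, where $|x|=2$ and $|e|=1$, and its differential sends $x^m$ to $mx^{m-1}e$. We read off the following.
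\begin{itemize}
\item The reduced integral homology of $\Sigma\Omega Y$ is $\zp/m$ in degree $2m>0$ and zero otherwise.
\item The degree $r$ map of $S^3$ acts on this group as multiplication by $r^m$.
\item If $a$ and $b$ generate $H_{2p-1}(\Omega Y;\Fp)$ and $H_{2p}(\Omega Y;\Fp)$, then $b^{k-1}a$ generates $H_{2pk-1}(\Omega Y;\Fp)$.
\end{itemize}

The next lemma disposes of the obstructions in those degrees where we know nothing about $R$.

\begin{lemma}\label{telescope}
The map $\zeta$ factors up to homotopy as $\Sigma\Omega Y\to T\to B$, where $T$ is simply connected. The reduced integral homology of $T$ is concentrated in the degrees $2m$ with $m\equiv1\bmod(p-1)$, and in these degrees $\Sigma\Omega Y\to T$ is an isomorphism on homology.
\end{lemma}

\begin{proof}
Let $g$ be the self-map of $\Sigma\Omega Y$ induced by the degree $r$ map of $S^3$. Since $B$ is a $p$-local infinite loop space, $[\Sigma\Omega Y,B]$ is a $\zp$-module. Since $\xi$ comes from a map defined on $S^3$, we have $\zeta\circ g=r\zeta$.

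Consider the polynomial $f(z)=\prod_{i=2}^{p-1}(z-r^i)$. The integer $f(r^m)$ is prime to $p$ if and only if $m\equiv1\bmod(p-1)$. We form a self-map $f(g)$ of $\Sigma\Omega Y$ by adding iterates of $g$ along the suspension coordinate, in any order. It acts as $f(r^m)$ on $H_{2m}$, so its mapping telescope $T$ has the stated homology. Furthermore $\zeta\circ f(g)=f(r)\zeta$. Hence the maps $f(r)^{-i}\zeta$ on the stages $i=0,1,2,\dots$ of the telescope extend to a map $T\to B$.
\end{proof}

The remaining obstructions can be detected on Moore spaces. We write $P^i=S^{i-1}\cup_pe^i$. The argument is related to the use of $p$-divisible attaching maps by Gray and Theriault in their construction of Anick's fibration \cite{GT10}.

\begin{lemma}\label{Moore}
Let $R$ be as in Theorem \ref{EM} and let $m=pk$ with $k\geq1$. Then there is a map $\varphi\colon P^{2m}\to\Sigma\Omega Y$ that is surjective on $H_{2m}(-;\Fp)$ and such that $\zeta\varphi$ lifts to $\widetilde{B}$.
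\end{lemma}

\begin{proof}
The space $Y$ is $(2p-1)$-connected with $\pi_{2p}Y=\mathbb{Z}/p$. Extend a generator to a map $\iota\colon P^{2p+1}\to Y$. The obstruction to lifting $\xi\iota$ on the bottom cell is a multiple of $\alpha_1\in\pi_{q-1}R$, which is zero. The obstruction on the top cell lies in $\pi_qR=0$. So $\xi\iota$ lifts, and hence so does $\zeta\circ\Sigma\Omega\iota$. It is therefore enough to find a $\varphi$ that factors through $\Sigma\Omega\iota$.

The adjoint $P^{2p}\to\Omega Y$ of $\iota$ is an isomorphism on $H_{2p-1}(-;\mathbb{Z})$, so its image in mod $p$ homology contains $a$ and $b$. Multiplying loops gives a map
\[
N=(P^{2p})^{\times(k-1)}\times S^{2p-1}\longrightarrow\Omega P^{2p+1}\xrightarrow{\ \Omega\iota\ }\Omega Y.
\]
The complex $N$ has a single top cell, of dimension $2m-1$. Its mod $p$ homology class is sent to a non-zero multiple of $b^{k-1}a$.

The top class of $\Sigma N$ is carried by the wedge summand $\Sigma(P^{2p})^{\wedge(k-1)}\wedge S^{2p-1}$. As $p$ is odd, we have $P^i\wedge P^j\simeq P^{i+j}\vee P^{i+j-1}$ in these dimensions \cite{Nei80}. So for $k\geq2$ the top class is carried by a wedge summand $P^{2m}$. For $k=1$ we use the pinch map $P^{2m}\to S^{2m}=\Sigma N$. In both cases we let $\varphi$ be the composite $P^{2m}\to\Sigma N\to\Sigma\Omega Y$.
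\end{proof}

\begin{proof}[Proof of Theorem \ref{EM}]
By Lemmas \ref{lifting} and \ref{telescope} it suffices to lift $T\to B$ to $\widetilde{B}$. We use the Moore--Postnikov tower $(\widetilde{B}_i)$ of (\ref{fibration}), which is principal because $B$ is simply connected. Given a lift to $\widetilde{B}_{i-1}$, the obstruction to lifting it to $\widetilde{B}_i$ is a class
\[
o\in H^{i+1}(T;\pi_iB^2GL_1R).
\]
This group vanishes unless $i=2m$ or $i=2m-1$, where $m=t(p-1)+1$ is divisible by $p$. In that case $t\equiv1\bmod p$ and $2m-2=tq$. For $i=2m$ the coefficient group is $\pi_{tq}R=0$.

For $i=2m-1$ the coefficient group is the $\Fp$-vector space $\pi=\pi_{tq-1}R$. So
\[
H^{2m}(T;\pi)=\Hom(H_{2m}(T;\Fp),\pi),
\]
and restriction along $P^{2m}\xrightarrow{\varphi}\Sigma\Omega Y\to T$ is injective on this group. The restriction of $o$ is the obstruction class of the induced lift $P^{2m}\to\widetilde{B}_{2m-2}$ of $\zeta\varphi$. As $P^{2m}$ is $(2m-2)$-connected, any two lifts of $\zeta\varphi$ to $\widetilde{B}_{2m-2}$ are homotopic over $B$. By Lemma \ref{Moore}, one of them lifts all the way to $\widetilde{B}$. Hence $o=0$.

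We obtain a compatible sequence of lifts, and so a lift to $\widetilde{B}$.
\end{proof}

\section{The cobar algebra}\label{cobar}

We now study the algebra that will turn out to be the endomorphism dga of Franke's model. Our goal is to lift it to the sphere spectrum. Such a lift exists when enough Hochschild cohomology vanishes, an idea that appears for example in work of Kaledin \cite{Kal10}. In our case the vanishing comes from the following fact.

\begin{lemma}\label{diagonal}
We have $\Tor_i^{E_*\otimes E_*}(\Gamma,E_*)=0$ for $i>0$.
\end{lemma}

\begin{proof}
We may forget the gradings. Write $w_i=\eta_R(v_i)$. The Tor groups are the homology of the Koszul complex $\mathcal{K}$ on the elements $w_1-v_1,\dots,w_n-v_n$ of $\Gamma$. We regard $\mathcal{K}$ as a complex of flat $E_*$-modules via $\eta_L$.

Let $\mathfrak{p}$ be a prime ideal of $E_*$ with residue field $k$. Let $h$ be the height of the formal group law over $k$, with $h=0$ in characteristic zero. We claim that $k\otimes_{E_*}\mathcal{K}$ has no homology above degree $h$.

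The $k$-algebra $k\otimes_{E_*}\Gamma$ classifies strict isomorphisms between this formal group law and the one with parameters $w_1,\dots,w_n$. In characteristic $p$, a strict isomorphism preserves the leading term of the $p$-series. So $w_i=v_i$ for $i\leq h$, and $k\otimes_{E_*}\Gamma$ is an algebra over
\[
D=k[w_1,\dots,w_{n-1},w_n^{\pm1}]/(w_1-v_1,\dots,w_h-v_h).
\]
If $h=0$, it equals $D$. If $h>0$, both formal group laws have height exactly $h$ over $D$. By Lazard's theorem \cite[Lecture 14]{Lur10}, their isomorphisms are classified by a filtered colimit of finite \'etale $D$-algebras. The leading coefficient of an isomorphism is a $(p^h-1)$st root of unity, so strictness is an open and closed condition. In both cases, $k\otimes_{E_*}\Gamma$ is flat over $D$. In $D$, the first $h$ of the elements $w_i-v_i$ are zero and the others form a regular sequence. This proves the claim.

Since $\mathfrak{p}$ contains $v_0,\dots,v_{h-1}$, its codimension is at least $h$. The ring $E_*$ is regular of finite dimension. So its minimal injective resolution $U^\bullet$ is finite, and $U^c$ is the sum of the injective hulls of the $E_*/\mathfrak{p}$ with $\mathfrak{p}$ of codimension $c$. Each hull is a union of finite length modules over the local ring at $\mathfrak{p}$. By the claim, $U^c\otimes_{E_*}\mathcal{K}$ has no homology above degree $c$. Hence $\mathcal{K}\simeq U^\bullet\otimes_{E_*}\mathcal{K}$ has no homology above degree zero.
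\end{proof}

The last step is a form of the acyclicity lemma of commutative algebra.

We work with \textbf{graded spectra} $X=(X_j)_{j\in\mathbb{Z}}$ under Day convolution, and call $j$ the \textbf{weight}. The functor $X\mapsto X^\oplus=\bigvee_jX_j$ is symmetric monoidal. We regard a graded $\zp$-module $M$ as the graded spectrum $(\Sigma^jHM_j)_j$. This is lax symmetric monoidal, and the modules over a graded ring in graded spectra form its derived category of graded modules.

\begin{definition}
For a comodule $M$, let $A(M)$ be the totalisation, in graded spectra, of the cosimplicial cobar construction $[s]\mapsto\Gamma^{\otimes s}\otimes_{E_*}M$. The \textbf{cobar algebra} is the graded commutative $\HZ$-algebra $A=A(E_*)$.
\end{definition}

Each $A(M)$ is an $A$-module, and
\[
\pi_{j-s}A(M)_j=\Ext^s_\A(E_*[j],M).
\]
Thus $A_j=0$ unless $q\mid j$, and the homotopy of $A_j$ lies in the degrees $j-d,\dots,j$. The functor $A(-)$ preserves filtered colimits and sends short exact sequences to cofibre sequences. Projection to cosimplicial degree zero gives an algebra map $A\to E_*$. For an $E_*$-module $U$, this projection and the counit of $\Gamma$ give an equivalence of $A$-modules $A(\Gamma\otimes_{E_*}U)\simeq U$.

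The natural map $E_*\wedge_AA(M)\to M$ is an equivalence for shifts of $E_*$. So it is an equivalence for lattices and, by Lemma \ref{indpure}, for $M=\Gamma$. As the primitives of $\Gamma$ are $\eta_R(E_*)$, we obtain an equivalence of $E_*\otimes E_*$-algebras
\begin{equation}\label{Gamma}
E_*\wedge_AE_*\simeq\Gamma.
\end{equation}

Let $A^e=A\wedge_{\HZ}A$ and let $\mathbb{L}$ be the fibre of the multiplication $A^e\to A$. For an $A$-module $N$, viewed as a symmetric bimodule, the spectrum of associative \textbf{derivations} is
\[
\Der(N)=\map_{A^e}(\mathbb{L},N),
\]
see \cite[Section 7.3.5]{HA}. Here $\map$ denotes the spectrum of weight-preserving maps.

\begin{proposition}\label{derivations}
For every comodule $M$, we have $\pi_{-s}\Der(A(M))=0$ for $s>d$.
\end{proposition}

\begin{proof}
By Theorem \ref{dimension} it suffices to show that $\Der(A(M))$ is connective when $M$ is injective. Passing to retracts, we may assume that $M=\Gamma\otimes_{E_*}U$ for an injective graded $E_*$-module $U$. Then $A(M)\simeq U$, and there is a cofibre sequence
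\[
\map_{A^e}(A,U)\longrightarrow HU_0\longrightarrow\Der(U).
\]
The first term is $\map_{E_*}(A\wedge_{A^e}E_*,U)$. By (\ref{Gamma}) we have
\[
A\wedge_{A^e}E_*\simeq(E_*\wedge_AE_*)\wedge_{E_*\otimes E_*}E_*\simeq\Gamma\otimes^L_{E_*\otimes E_*}E_*.
\]
By Lemma \ref{diagonal}, this is an ordinary graded module. As $U$ is injective, the first term of the cofibre sequence is concentrated in degree zero, like the second. So the third is connective.
\end{proof}

We will use two standard facts about square-zero extensions, for which we refer to \cite[Section 7.4.1]{HA}.
\begin{itemize}
\item[(a)] Let $k\to\HZ$ be a map of commutative ring spectra and let $A'$ be a graded $k$-algebra with $A'\wedge_k\HZ\simeq A$. By base change, the $k$-linear derivations of $A'$ with values in an $A$-module $N$ form the spectrum $\Der(N)$. So if $\pi_{-1}\Der(N)=0$, then every square-zero extension of the $k$-algebra $A'$ by $N$ has a section.
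\item[(b)] Let $k'\to k$ be a square-zero extension of commutative algebras by $N$, and let $D$ be an associative $k'$-algebra. Then $D\to D\wedge_{k'}k$ is a square-zero extension by $D\wedge_{k'}N$. To see this, smash the pullback square defining $k'$ with $D$ over $k'$.
\end{itemize}

\begin{proposition}\label{spherical}
There is a graded ring spectrum $\widetilde{A}$ with an equivalence of $\HZ$-algebras $\widetilde{A}\wedge\HZ\simeq A$, such that $\widetilde{A}_j$ is $(j-d)$-connective for all $j$.
\end{proposition}

\begin{proof}
We lift $A$ along the Postnikov tower of $\sph$, starting at $\tau_{\leq q-2}\sph=\HZ$. Let $m\geq q-1$ and $k=\tau_{\leq m-1}\sph$. Suppose that $A'$ is a graded $k$-algebra that lifts $A$ and has the stated connectivity.

Put $k^+=k\oplus\Sigma^{m+1}H\pi_m\sph$. Then $\tau_{\leq m}\sph$ is the pullback of two sections $\eta,\eta_0\colon k\to k^+$, where $\eta_0$ is the trivial one. We regard $\eta^*A'$ as a $k$-algebra via $\eta_0$. By (b), it is a square-zero extension of $A'$ by
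\[
A'\wedge_k\Sigma^{m+1}H\pi_m\sph\simeq\Sigma^{m+1}A(E_*\otimes\pi_m\sph).
\]
Since $m+2>d$, it has a section by (a) and Proposition \ref{derivations}. The section extends to a map of $k^+$-algebras $\eta_0^*A'\to\eta^*A'$. This map is an equivalence, because it becomes one after base change to $k$.

We use this equivalence to form the $\tau_{\leq m}\sph$-algebra $A''=A'\times_{\eta^*A'}A'$. Connective modules can be glued along this pullback square of rings \cite[Theorem 16.2.0.2]{SAG}. Applying this to a suspension of each weight shows that $A''$ lifts $A'$. The fibre of $A''_j\to A'_j$ is $(j-d+m)$-connective.

Let $\widetilde{A}$ be the limit of the resulting tower. Then $\widetilde{A}_j$ is $(j-d)$-connective. The map $\widetilde{A}_j\wedge\HZ\to A_j$ factors as
\[
\widetilde{A}_j\wedge\HZ\longrightarrow A'_j\wedge\HZ\longrightarrow A'_j\wedge_k\HZ\simeq A_j.
\]
The connectivity of both arrows tends to infinity with $m$, so the composite is an equivalence.
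\end{proof}

\section{Recognising Franke's model}\label{Franke}

In this section we show that $\widetilde{A}^\oplus$ maps to the ring spectrum $R$ of any model. We then combine this map with the one from Section \ref{unit}.

We need a multiplicative form of the Adams filtration. The construction below is a small version of the deformations used in \cite{Pst21}, \cite{PP21} and \cite{Bar23}.

A \textbf{filtered spectrum} $\dots\to X_{j+1}\to X_j\to\dots$ is the same as a graded module over $\sph[\tau]$, where $\tau$ has weight $-1$. The colimit and the associated graded $X/\tau$ are symmetric monoidal functors. The quotients $\sph[\tau]/\tau^m$ form a tower of square-zero extensions of commutative algebras. The Whitehead tower $\nu X=(\tau_{\geq j}X)_j$ is lax monoidal in $X$, and it has colimit $X$ and associated graded $\pi_*X$. For these facts see \cite[Section 2]{Bar23}.

\begin{proposition}\label{filtration}
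For every model there is a filtered ring spectrum $\R$ with colimit $R$ and with $\R/\tau\simeq A$ as graded ring spectra, such that $\R_j$ is $(j-d)$-connective for all $j$.
\end{proposition}

\begin{proof}
Choose a resolution of $E_*$ by pure injectives $I^0,\dots,I^d$ and realise it by an Adams resolution (\ref{resolution}) of $S$. Put
\[
J=\textstyle\bigvee_sJ^s,\qquad I=HJ,\qquad Q=F(J,J),\qquad P=F(S,J).
\]
For a comodule $M$, let $M^\vee$ be the graded group of maps from $M$ to $I$. Then $F(X,J)$ is a left $Q$-module with homotopy $(HX)^\vee$. In particular, $Q_*=I^\vee$ and $P_*=E_*^\vee$.

The map $F(S,X)\to F_Q(F(X,J),P)$ is an equivalence for $X=J$. So it is an equivalence on the thick subcategory generated by $J$, which contains $S$. This shows that $R^{op}\simeq F_Q(P,P)$ as ring spectra.

The cofibre sequences $F(Y^{s+1},J)\to F(J^s,J)\to F(Y^s,J)$ are short exact on homotopy groups, so $\nu$ preserves them. Hence $\nu P$ lies in the thick subcategory of $\nu Q$-modules generated by $\nu Q$. We define $\R$ to be the opposite of the filtered endomorphism ring $F_{\nu Q}(\nu P,\nu P)$. Since $\nu P$ is perfect, forming its endomorphisms commutes with the colimit and with the associated graded. So $\R$ has colimit $R$, and $\R/\tau$ is the opposite of the graded ring spectrum $F_{Q_*}(P_*,P_*)$.

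The graded spectrum $A(I)$ has commuting actions of $A$ and $Q_*$. As $I$ is injective, $A(I)\simeq P_*$ as a $Q_*$-module. This gives a ring map $A\to F_{Q_*}(P_*,P_*)$. Its underlying map is the case $M=E_*$ of the natural map
\[
A(M)\longrightarrow F_{Q_*}(M^\vee,A(I)).
\]
The latter is an equivalence for summands of $I$, and both sides send short exact sequences to cofibre sequences. So it is an equivalence for $M=E_*$. As $A$ is commutative, we conclude that $\R/\tau\simeq A$.

Finally, $\R$ lies in the thick subcategory of filtered spectra generated by $\nu P$. So the connectivity of $\R_j$ tends to infinity with $j$. The stated bound now follows from the bound for the graded pieces.
\end{proof}

\begin{lemma}\label{comparison}
The map $\widetilde{A}\to A\simeq\R/\tau$ lifts to a map of graded ring spectra $\widetilde{A}\to\R$.
\end{lemma}

\begin{proof}
By the connectivity bound, $\R$ is the limit of the $\R/\tau^m$. By (b), the map $\R/\tau^{m+1}\to\R/\tau^m$ is a square-zero extension for $m\geq1$. Its fibre is the $A$-module $N$ with $N_j=A_{j+m}$, that is, $N=\Sigma^mA(E_*[-m])$. Given a lift $\widetilde{A}\to\R/\tau^m$, we pull this extension back to $\widetilde{A}$. By (a), the next lift exists if $\pi_{-1}\Der(N)=0$.

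If $q\nmid m$, then $N$ vanishes in all weights divisible by $q$, while $A^e$ and $\mathbb{L}$ vanish in all other weights. So $\Der(N)=0$. If $q\mid m$, then $m+1>d$ and Proposition \ref{derivations} applies.
\end{proof}

\begin{theorem}\label{algebraic}
Let $\C$ be a monoidal model such that $\alpha_1=0$ in $\pi_*R$. Then $R\simeq A^\oplus$ as ring spectra, and there is an equivalence between $\C$ and Franke's model that preserves the unit.
\end{theorem}

\begin{proof}
The map of Lemma \ref{comparison} extends to a map of filtered ring spectra $\widetilde{A}\wedge\sph[\tau]\to\R$. Its colimit is a ring map $f\colon\widetilde{A}^\oplus\to R$. By Corollary \ref{groups} and Theorem \ref{EM}, there is also a ring map $u\colon\HZ\to R$. Since $R$ is an $\EE_2$-ring spectrum, its multiplication is a map of ring spectra. So we obtain a map of ring spectra
\[
\theta\colon A^\oplus\simeq\widetilde{A}^\oplus\wedge\HZ\xrightarrow{\ f\wedge u\ }R\wedge R\longrightarrow R
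\]
whose restriction to $\widetilde{A}^\oplus$ is $f$.

Let $i$ be an integer and let $j$ be the multiple of $q$ with $j-q<i\leq j$. Then $\pi_iA^\oplus=\pi_iA_j$. Both of the maps
\begin{equation}\label{zigzag}
\pi_iA_j\longleftarrow\pi_i\R_j\longrightarrow\pi_iR
\end{equation}
are isomorphisms. For the first, this holds because $\R_{j+1}\simeq\R_{j+q}$ is $(j+q-d)$-connective. For the second, the cofibre of $\R_j\to R$ is built from the $A_l$ with $l\leq j-q$, so it has no homotopy above degree $j-q$.

By the construction of $f$, the map $\pi_i\theta$ agrees with the isomorphism (\ref{zigzag}) on the image of $\pi_i\widetilde{A}_j\to\pi_iA_j$. The fibre of $\widetilde{A}_j\to A_j$ is $\widetilde{A}_j\wedge\tau_{\geq1}\sph$, which is $(j-d+q-1)$-connective. So this image is all of $\pi_iA_j$, and $\theta$ is an equivalence.

Franke's model is itself a monoidal model. Its endomorphism ring spectrum comes from a dga, so $\alpha_1$ vanishes there too. Hence that ring spectrum is also equivalent to $A^\oplus$, and Morita theory completes the proof.
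\end{proof}

\section{Recognising the standard model}\label{standard}

We now turn to a model in which $\alpha_1\neq0$ in $\pi_*R$. Let
\[
G\colon\Sp\longrightarrow\C,\qquad GX=X\wedge S,
\]
be the colimit-preserving functor that sends $\sph$ to $S$. It is defined on $p$-local spectra because $H$ is conservative, so that $\C$ is $p$-local. As $S$ is compact, $F(S,GX)\simeq R\wedge X$. We are going to compare the homology theories $HG$ and $E_*$, starting at height one.

\begin{proposition}\label{homology}
Assume that $\alpha_1\neq0$ in $\pi_*R$. Then there is a $\Zp$-linear isomorphism of comodules
\[
\Zp\otimes HG(Z)\cong\Zp\otimes E_*(Z)
\]
that is natural on the homotopy category of ind-pure spectra $Z$.
\end{proposition}

\begin{proof}
Let $v\colon\Sigma^q\sph/p\to\sph/p$ be the Adams map. Since $\alpha_1$ factors through $v$, we have $Gv\neq0$. The comodule $HG(\sph/p)=E_*/p$ is pure, so $HGv\neq0$ by Lemma \ref{collapse}. As $E_*/p$ has no $v_1$-torsion, $\rho HGv$ is a non-zero map $(K_*/p)[q]\to K_*/p$. It is an isomorphism because $K_*/p$ is a graded field.

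The functor $\lambda HG$ is a homology theory, so it has the form $\pi_0(K'\wedge-)$ for a spectrum $K'$. We have $\pi_*K'\cong K_*$ additively, and we have just seen that $K'\wedge v$ is an equivalence. The cone of $v$ is self-dual up to suspension, so the mod $p$ homotopy of $K'$ is periodic under the Adams map. By Bousfield's characterisation of $K$-local spectra \cite[Section 4]{Bou79}, this means that $K'$ is $K$-local. Hence its $p$-completion $K'_p$ is $K(1)$-local.

A generator of $\pi_0K'_p$ gives a map $L_{K(1)}\sph\to K'_p$. We would like to extend it along the first map in the cofibre sequence
\[
L_{K(1)}\sph\longrightarrow K_p\xrightarrow{\ \psi-1\ }K_p.
\]
The obstruction lies in $[K_p,K'_p]_{-1}=[K,K'_p]_{-1}$. As $K$ is ind-pure with countable homotopy, it is a telescope of pure finite spectra $X_i$. The groups $[X_i,K'_p]_*$ are finitely generated $\Zp$-modules and vanish outside the degrees divisible by $q$. So there is no $\lim^1$-term, and the obstruction group is zero.

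We obtain a map $K_p\to K'_p$ that is an isomorphism on $\pi_0$. The mod $p$ homotopy of both sides is concentrated in degrees divisible by $q$ and is periodic under $v$. So the map is an equivalence. For finite $X$ it gives a natural isomorphism of $\Zp$-modules
\begin{equation}\label{lambda}
\Zp\otimes\lambda(E_*X)\cong\Zp\otimes\lambda(HGX).
\end{equation}

Now let $X$ be pure finite, so that $E_*X$ and $HGX$ are lattices. If $X$ is a sphere, then $\psi$ acts by the same scalar on both sides of (\ref{lambda}). In general, $X$ receives a rational equivalence from a wedge of spheres $S^{tq}$, and both sides are torsion-free. Hence (\ref{lambda}) commutes with $\psi$.

For lattices $V$ and $W$, Lemma \ref{lattices} and flat base change give
\[
\Zp\otimes\Hom_\A(V,W)\cong\Hom_{\Zp[\psi]}(\Zp\otimes\lambda V,\Zp\otimes\lambda W).
\]
So (\ref{lambda}) and its inverse lift uniquely to elements of the groups on the left. By uniqueness, these lifts define a natural isomorphism $\Zp\otimes E_*X\cong\Zp\otimes HGX$. Passing to filtered colimits extends it to all ind-pure spectra.
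\end{proof}

\begin{theorem}\label{topological}
Let $\C$ be a model such that $\alpha_1\neq0$ in $\pi_*R$. Then $G$ induces an equivalence $L_n\Sp\simeq\C$.
\end{theorem}

\begin{proof}
We show that the unit $\sph\to R$ is an $E$-localisation. Throughout we use that $\Zp$ is faithfully flat over $\zp$.

The functors $\Ext^s_\A(E_*[j],-)$ commute with $\Zp\otimes-$, as the cobar complex shows. So by Proposition \ref{homology}, the groups $\Ext^s_\A(E_*[j],HGE)$ vanish unless $s=0$ and $q\mid j$. Hence
\[
\pi_j(R\wedge E)=[GS^j,GE]=\Hom_\A(HGS^j,HGE),
\]
and this is zero unless $q\mid j$. Let $q\mid j$. After tensoring with $\Zp$, naturality in Proposition \ref{homology} identifies $\pi_jE\to\pi_j(R\wedge E)$ with the map $\pi_jE\to\Hom_\A(E_*S^j,E_*E)$, which is bijective. So $\sph\to R$ is an $E$-equivalence.

It remains to see that $R$ is $E$-local. Let $X^s$ be the $s$th smash power of the cofibre of $\sph\to E$, so that there are cofibre sequences $X^s\to E\wedge X^s\to X^{s+1}$. The complex
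\[
0\longrightarrow\sph\longrightarrow E\wedge X^0\longrightarrow E\wedge X^1\longrightarrow\cdots
\]
is exact in $E$-homology, and its terms are retracts of smash powers of $E$. By Lemma \ref{indpure} and Proposition \ref{homology}, it is also exact after applying $HG$. It follows by induction that each $HG(X^s)\to HG(E\wedge X^s)$ is injective. So $HG$ kills the connecting maps $\Sigma^{-1}X^{s+1}\to X^s$.

By Lemma \ref{collapse}, $G$ sends the composite $\Sigma^{-d-1}X^{d+1}\to\sph$ to zero. Thus $S$ lies in the thick subcategory generated by the $G(E\wedge X^s)$. Applying $F(S,-)$, we see that $R$ lies in the thick subcategory generated by the $E$-local spectra $R\wedge E\wedge X^s$.

We conclude that $R\simeq L_n\sph$ as ring spectra. Since $L_n$ is smashing, the category of $R$-modules is $L_n\Sp$, and $G$ corresponds to the localisation functor.
\end{proof}

\section{Monoidal models}\label{monoidal}

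Putting the two cases together gives our main result. It contains the theorem of the introduction.

\begin{theorem}\label{main}
Let $n\geq1$ and $2p-2>n^2+n$. Up to equivalence, exactly two stable $\infty$-categories underlie monoidal models, namely $L_n\Sp$ and Franke's model. A monoidal model is monoidally equivalent to the first if $\alpha_1$ acts non-trivially on its unit. Otherwise it is equivalent to the second, by an equivalence that preserves the unit.
\end{theorem}

\begin{proof}
Both categories are monoidal models by Section \ref{models}. They are not equivalent, since $\alpha_1$ acts non-trivially on $L_n\sph$ but trivially on every object of Franke's model. Theorems \ref{algebraic} and \ref{topological} show that there are no others.

For a monoidal model the functor $G$ is monoidal, as $\Sp$ is the unit among $p$-local presentable stable $\infty$-categories. So the equivalence of Theorem \ref{topological} is monoidal. It is symmetric monoidal if $\C$ is.
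\end{proof}

An equivalence between the $\infty$-categories of two combinatorial model categories comes from a zig-zag of Quillen equivalences. So in the language of \cite{BR11} the theorem reads as follows.

\begin{corollary}
Let $2p-2>n^2+n$ and let $\mathcal{M}$ be a combinatorial stable monoidal model category with cofibrant unit. Assume that there is a unit-preserving triangulated equivalence $\Ho(L_n\Sp)\simeq\Ho(\mathcal{M})$. Then $\mathcal{M}$ is Quillen equivalent either to $E(n)$-local spectra or to quasi-periodic chain complexes of $E(n)_*E(n)$-comodules.
\end{corollary}

One can also ask that the equivalence of homotopy categories respects the smash product. We call a presentably symmetric monoidal stable $\infty$-category a \textbf{tensor model} if its homotopy category is equivalent to $\Ho(L_n\Sp)$ as a tensor triangulated category.

\begin{corollary}\label{tensor}
If $2p-2>n^2+3n$, then exactly two stable $\infty$-categories underlie tensor models. If $n=1$ and $p=3$, then every tensor model is symmetric monoidally equivalent to $L_1\Sp$.
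\end{corollary}

\begin{proof}
For $2p-2>n^2+3n$, Franke's model is a tensor model by \cite[Section 1.1]{Bar23}. So the first statement follows from Theorem \ref{main}.

For the second we use the Moore spectrum, as in \cite[Section 1.1]{Bar23}. The associator of the unital multiplication on $\sph/3$ factors through $\alpha_1$, and $L_1\sph/3$ has no homotopy associative unital multiplication. Suppose that $\alpha_1$ acts trivially on the unit of a tensor model. Then $G(\sph/3)$ is an associative algebra in its homotopy category. But this object is the cone of $3$ on the unit, so it corresponds to $L_1\sph/3$. This is a contradiction, so we are in the first case of Theorem \ref{main}.
\end{proof}

Together with Roitzheim's rigidity theorem at $p=2$, this settles height one. There is one tensor model for $p\leq3$, and for $p\geq5$ there are two underlying stable $\infty$-categories.

Two questions remain. The first is whether Franke's model carries monoidal structures other than the one of \cite{BR11}. Theorem \ref{algebraic} determines $R$ as a ring spectrum but does not determine its $\EE_2$-structure. The second is Barkan's question of how small $p$ can be for Franke's model to be a tensor model. For $n\geq2$ and $n^2+n<2p-2\leq n^2+3n$ we do not know the answer. By Theorem \ref{main}, any exotic tensor model in that range has Franke's model as its underlying stable $\infty$-category.

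\end{document}
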